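# Exact limits of estimation with subquadratic memory in a spiked population model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a spiked population model with $p/n\to y$, a spike eigenvalue $\alpha>1$ produces an outlying sample eigenvalue only if $\alpha>1+\sqrt y$. Below this value principal component analysis fails, although a sparse spike direction can still be found by exhaustive search. It is conjectured that no efficient method passes this threshold, and more generally that none improves on approximate message passing. This paper proves both statements, without any hardness assumption, when efficiency is measured by memory. The observations are Gaussian and the spike direction has i.i.d. sub-Gaussian coordinates. We show that no algorithm making $T$ passes over the sample with $M$ bits of memory, $MT=o(p^2)$, can cross the first stable fixed point of message passing, whatever its running time. The order $p^2$ cannot be improved. The main tool is a theorem on the Gaussian fluctuations that remain in random quadratic forms after conditioning on an arbitrary event of probability $e^{-o(p^2)}$.

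**Résumé.** Dans un modèle de covariance à valeur propre isolée, nous majorons la précision de tout estimateur de la direction principale qui lit $T$ fois l'échantillon avec $M$ bits de mémoire, où $MT=o(p^2)$. La borne est celle des algorithmes de passage de messages. En particulier, le seuil spectral $1+\sqrt y$ est le seuil exact pour ces estimateurs, même lorsque la direction est parcimonieuse.

## 1. Introduction

Consider $n$ observations in dimension $p$, with $p/n\to y$. In the spiked population model of Johnstone [19], their covariance matrix differs from the identity in a few directions only. The effect on the sample spectrum is well understood. A spike $\alpha>1$ detaches a sample eigenvalue from the Marčenko–Pastur bulk exactly when $\alpha>1+\sqrt y$ [3, 4]. Only then is the leading sample eigenvector correlated with the spike direction [26]. Bai and Yao [2] found the fluctuations of the detached eigenvalues, and their theorem has since been widely extended, see for instance [8, 18].

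These results concern one estimator. They do not say whether $1+\sqrt y$ is a limit of principal component analysis (PCA) or a limit of the problem. It is not a statistical limit, because a sufficiently sparse direction can be recovered for any fixed $\alpha>1$ by exhaustive search (see [22] for the exact statistical limits). Yet when the proportion of nonzero coordinates is fixed and their signs are random, no practical method is known to work below $1+\sqrt y$. Following Lesieur, Krzakala and Zdeborová [21], the best accuracy of efficient methods is expected to be that of approximate message passing (AMP).

The evidence for this is of three kinds.

* Reductions from the planted clique problem [7, 10] are conditional. They concern vanishing sparsity and do not identify constants.
* Exact constants are known for algorithms of a prescribed form. These are first-order methods with a bounded number of iterations [11, 14, 25] and low-degree polynomials [5, 24, 30]. Lower bounds on the number of matrix–vector products needed for PCA are given in [29].
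* Lower bounds for arbitrary algorithms with limited memory or communication are known for sparse and tensor PCA and related problems [12, 13, 28]. They give orders of magnitude, whereas the gap considered here is a constant factor in the sample size.

In this paper we obtain the exact constant for arbitrary algorithms with limited memory. An algorithm may read the sample $T$ times, keep $M$ bits between two observations, and compute anything. We prove that if $MT\le\delta p^2$, then, except on an event of exponentially small probability, its squared correlation with the spike direction is at most $q_*+\varepsilon$. Here $q_*$ is the fixed point of AMP defined in (2.3), and $\delta>0$ depends on $\varepsilon$. For centered coordinates, $q_*=0$ when $\alpha<1+\sqrt y$. For sparse directions the conclusion fails with $Cp^2$ bits. The same bound holds for interactive distributed estimation with $\delta p^2$ bits of communication. To our knowledge, no earlier memory or communication bound locates this threshold. We make no claim about polynomial-time algorithms that store the whole sample covariance matrix.

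Several tools are borrowed. The passage from memory to communication is that of [1], used for estimation in [12, 13]. Following the posterior along a computation, and discarding the parameters on which it concentrates, is an idea of [16, 27]. We also use Gaussian conditioning [6, 9], strong converses by change of measure [32], and the combination of a second moment bound with concentration [15]. The main new ingredient is Theorem 7.1. It gives, with the sharp variance, the Gaussian fluctuation left in a vector of quadratic forms after $o(p^2)$ arbitrary bits have been revealed.

Section 2 describes the model and recalls what PCA and AMP achieve. The main results are in Section 3. Section 4 treats examples and Section 5 gives extensions. The proofs are in Section 6. They rely on Theorem 7.1, which is stated and proved in Section 7.

## 2. Spiked population model and estimators with limited memory

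Let $G$ be a nondegenerate law on $\mathbb R$ with $\int t^2\,dG=1$ and $\int e^{\lambda_0t^2}dG<\infty$ for some $\lambda_0>0$. Let $x=(x_1,\dots,x_p)^{\mathrm T}$ have i.i.d. coordinates of law $G$, and put $v=x/\sqrt p$. Given $v$, the columns of the $p\times n$ matrix $X$ are i.i.d. centered Gaussian vectors with covariance matrix
$$V=I+\beta vv^{\mathrm T},\qquad\beta>0 .$$
The spike eigenvalue tends to $\alpha=1+\beta$. We write $S=n^{-1}XX^{\mathrm T}$ and assume that $p/n\to y\in(0,\infty)$. The law $G$ and the number $\beta$ are fixed and known. The accuracy of a unit vector $\hat v$ is measured by
$$R(\hat v)=\langle\hat v,v\rangle^2/|v|^2 .$$
For the leading eigenvector of $S$, it converges to
$$q_{\rm PCA}=\frac{(\beta^2-y)_+}{\beta^2+\beta y},\tag{2.1}$$
see [8, 26].

For independent $\xi\sim G$ and $g\sim\mathcal N(0,1)$, let $\operatorname{mmse}(\gamma)$ be the least mean squared error in estimating $\xi$ from $\gamma\xi+\sqrt\gamma\,g$. Define
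$$\gamma(q)=\frac{\beta^2q}{y(1+\beta q)},\qquad\Phi(q)=1-\operatorname{mmse}(\gamma(q)),\tag{2.2}$$
$$q_*=\inf\{q\in(0,1]:\Phi(q)<q\}.\tag{2.3}$$
The function $\Phi$ is continuous and strictly increasing, and $\Phi(1)<1$. Hence $q_*<1$.

We recall the performance of AMP [23, 33]. Suppose that $G$ is symmetric with bounded support and that $\beta^2>y$. The algorithm starts from the le&#8203;ading eigenvector of $S$. Each iteration consists of products by $X$ and $X^{\mathrm T}$ and of Lipschitz coordinatewise maps. For every fixed $t$, the accuracy of the $t$th estimate converges in probability to the $t$th iterate $\Phi^{t}(q_{\rm PCA})$. This fact is used only to show that our bound is attained.

We study two classes of estimators. In both, all maps are arbitrary measurable functions, and may depend on an unlimited random seed independent of $(v,X)$.

An *$(M,T)$-algorithm* reads the columns of $X$ in order, $T$ times. Its state belongs to $\{0,1\}^M$. Each new state is a function of the old state, the current column and the time. The estimate is a function of the final state.

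In an *$(m,B)$-protocol*, the columns are divided in advance among sites, each of which holds at most $n/m$ of them. The sites write $B$ bits on a common board. The bits already written determine which site writes next. The new bit is a function of these bits and of the data of that site. The estimate is a function of the transcript $\Pi\in\{0,1\}^B$.

An $(M,T)$-algorithm gives an $(m,2mMT)$-protocol for every $m\le n$: cut the sample into at most $2m$ consecutive blocks, and write down the state at the end of each block. For a fixed seed, the set of matrices that produce a given transcript is a product of sets, one for each site. We identify a transcript with this set.

## 3. Main results

The aim is to bound $R(\hat v)$ for all protocols with $B\le\delta p^2$. The proof follows one quantity along the protocol, which we introduce first.

### 3.1. A change of parameter and the random vector $Sz$

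Put
$$z=\Big(\frac{\beta}{1+\beta|v|^2}\Big)^{1/2}v,\qquad\theta=\frac\beta{1+\beta}.$$
The map $v\mapsto z$ is a Lipschitz bijection onto the open unit ball, and $V^{-1}=I-zz^{\mathrm T}$. Fixed deviations of $|z|^2$ from $\theta$ have exponentially small probability. The law of $X$ given $z$ is defined for every $z$ in the ball.

The $i$th coordinate of $Sz$ carries the information on $x_i$ when the other coordinates of $x$ are known. We therefore measure how much Gaussian noise is left in $Sz$ after conditioning. For a random vector $Y$ in $\mathbb R^p$, let
$$D_s(Y)=\inf_\rho W_2^2\big(\operatorname{law}(Y),\ \rho*\mathcal N(0,sI)\big),$$
where $W_2$ is the Wasserstein distance and $\rho$ ranges over probability measures. We write $D_s(Y\mid\cdot\,)$ for the same functional of a conditional law.

Fix $q_0\in(0,1)$ with $\Phi(q_0)<q_0$. Then one can choose numbers
$$r_0=\theta(1-q_0)<r_1<r_2<\theta\operatorname{mmse}(\gamma(q_0)).\tag{3.1}$$
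Put $s=r_0/(1-r_0)$, $r_3=(1+\theta)/2$ and $C_0=4r_3/(1-r_3)$. A direct computation gives
$$\gamma(1)-\theta s/y=\gamma(q_0).\tag{3.2}$$
For a set $A$ of $p\times n$ matrices with positive measure, define
$$\mathcal D(A,z)=D_{s/n}(Sz\mid X\in A,\ z).$$

### 3.2. Residual noise and concentration of the posterior

The first proposition says that residual noise prevents accurate estimation. It holds for any statistic of the sample.

**Proposition 3.1.** *Let $\varrho,c_0>0$. There is $c>0$ such that the following holds for large $p$. Let $\Pi$ be a function of $X$ with finitely many values $\pi$, and let the sets $\mathcal B_\pi\subset\mathbb R^p$ satisfy*
$$\mathbb P\big(z\notin\mathcal B_\Pi,\ \mathcal D(\Pi,z)>c\big)\le e^{-c_0p}.\tag{3.3}$$
*Then, for every $\mathbb R^p$-valued function $\hat z$ of $\Pi$,*
$$\mathbb P\big(|z-\hat z|^2\le r_2,\ \operatorname{dist}(z,\mathcal B_\Pi)>\varrho\big)\le e^{-cp}.\tag{3.4}$$

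The second proposition goes the other way. A product set can remove the noise only for parameters that are already well localized. Given $c,\delta>0$, let $\mathcal B(A)$ be the set of $z$ such that $\mathcal D(A,z)>c$ and
$$|z|^2\le r_3,\qquad\mathbb E[z^{\mathrm T}Sz\mid X\in A,z]\le C_0,\qquad\mathbb P(X\in A\mid z)\ge e^{-\delta p^2}.\tag{3.5}$$

**Proposition 3.2.** *For every $c>0$ there is an integer $m$ such that, if $\delta=\delta_p\to0$, the following holds for large $p$. Divide the columns into blocks with sizes in $[n/m,3n/m]$, and let $A$ be a product of sets over these blocks. Then every finite measure $\nu$ carried by $\mathcal B(A)$ satisfies*
$$\nu(\mathcal B(A))\le e^{cp/2}\sup_{z_0\in\mathbb R^p}\nu\{|z-z_0|^2\le r_1\}.$$

### 3.3. The limit of estimation

**Theorem 3.1.** *For every $q>q_*$ there are an integer $m$ and constants $\delta,c>0$, depending only on $(G,\beta,y,q)$, such that for large $p$*
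$$\mathbb P\big(R(\hat v)>q\big)\le e^{-cp}$$
*for every $(m,B)$-protocol with $B\le\delta p^2$, and for every $(M,T)$-algorithm with $MT\le\delta p^2$.*

**Corollary 3.1 (The spectral threshold).** *Let $G$ have mean zero. If $1<\alpha<1+\sqrt y$, then $R(\hat v)\to0$ in probability for every sequence of $(M,T)$-algorithms with $MT=o(p^2)$. If $\alpha>1+\sqrt y$, a positive limiting accuracy is attained with $M=O(p\log p)$ and $T=O(\log p)$.*

**Corollary 3.2 (Optimality of AMP).** *Let $G$ be symmetric with bounded support, and fix $\beta$. For all $y$ outside a countable set, the supremum of $\limsup\mathbb E R(\hat v)$ over all sequences of $(M,T)$-algorithms with $MT=o(p^2)$ equals $q_*$. It is approached by polynomial-time algorithms with $M=O(p\log p)$ and $T=O(\log p)$.*

Thus the best accuracy is the same over the whole range $p\log^2p\ll MT\ll p^2$, and in this range unlimited running time is of no help.

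## 4. Examples

### 4.1. A Gaussian direction

For $G=\mathcal N(0,1)$ we have $\Phi(q)=\gamma(q)/(1+\gamma(q))$, and (2.3) gives $q_*=q_{\rm PCA}$. The bound of Theorem 3.1 is then Paul's formula (2.1).

### 4.2. A sparse binary direction

Let $G$ put mass $1-\rho$ at $0$ and mass $\rho/2$ at each of $\pm\rho^{-1/2}$. If $\beta^2<y$, then $q_*=0$ for every $\rho>0$. We check that for small $\rho$, one pass with $Cp^2$ bits gives an accuracy close to one. The order $p^2$ in Theorem 3.1 is therefore optimal.

Let $\mathcal W$ be the set of unit vectors with at most $2\rho p$ nonzero coordinates, all of the same modulus. It contains $v/|v|$ with probability tending to one. Also $\log|\mathcal W|\le h(\rho)p$, where $h(\rho)\to0$ as $\rho\to0$. For fixed $w\in\mathcal W$, the variable $|X^{\mathrm T}w|^2/(1+\beta\langle w,v\rangle^2)$ is $\chi^2_n$. A union bound gives, with probability tending to one,
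$$n^{-1/2}|X^{\mathrm T}w|=(1+\beta\langle w,v\rangle^2)^{1/2}+O(\sqrt{h(\rho)})\qquad\text{for all }w\in\mathcal W .$$

Round the entries of $X$ to multiples of $\tau$, independently and without bias. The resulting matrix $\tilde X$ can be stored in $C(\tau)p^2$ bits, and $\|\tilde X-X\|=O(\tau\sqrt n)$, again with probability tending to one. The maximizer of $|\tilde X^{\mathrm T}w|$ over $\mathcal W$ then has accuracy $1-O(\sqrt{h(\rho)}+\tau)$.

### 4.3. Iterative methods

Suppose that a method uses the data only through products of $X$ or $X^{\mathrm T}$ with adaptively chosen vectors, computed block by block with $O(\log p)$ bits per coordinate. Each product costs $O(p\log p)$ bits of communication. Theorem 3.1 therefore covers $o(p/\log p)$ iterations, with arbitrary processing of the whole history. This includes gradient methods and thresholded power iterations. The theorem also covers procedures in which each site repeatedly samples from its exact posterior, or solves a combinatorial problem, given everything on the board.

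## 5. Some extensions

Theorem 3.1 remains valid for the covariance matrix $I+\beta vv^{\mathrm T}+\Sigma_p$, where $\Sigma_p$ is any nonnegative matrix independent of $v$. Indeed, each site can add independent $\mathcal N(0,\Sigma_p)$ vectors to its observations, using the seed. In particular, consider several independent spikes,
$$V=I+\sum_k\beta_kv_kv_k^{\mathrm T}.$$
The accuracy for $v_k$ is bounded by the value (2.3) computed from $\beta_k$ and the law of $v_k$, even when the other directions are given.

The estimate may also be a subspace $E$ of dimension $o(p)$. Its unit sphere has an $\varepsilon$-net with $e^{o(p)}$ points, each of which is an estimator. The exponential bound gives $|P_Ev|^2\le q_*+o_P(1)$, where $P_E$ is the orthogonal projection on $E$.

We do not treat spikes smaller than one, non-Gaussian populations, or the problem of testing for the presence of a spike.

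## 6. Proofs of Propositions 3.1, 3.2 and Theorem 3.1

### 6.1. Preliminary results and useful lemmas

We write $\mathrm{KL}$ for relative entropy and $P_U^\perp=I-P_U$. We use Gaussian concentration in two forms [20]. If a set has standard Gaussian measure at least $1/2$, the points at distance more than $t$ from it have measure at most $e^{-t^2/2}$. Each tail of an $L$-Lipschitz function about its mean is at most $e^{-t^2/(2L^2)}$. We also use Talagrand's inequality [31]: for an orthogonal projection $P$,
$$W_2^2\big(\rho,\mathcal N(h,\sigma^2P)\big)\le2\sigma^2\,\mathrm{KL}\big(\rho\,\|\,\mathcal N(h,\sigma^2P)\big).\tag{6.1}$$

Given $v$, the matrix $P_v^\perp X$ is independent of $X^{\mathrm T}v$. On an enlarged probability space we can therefore write
$$Sv=\frac{v^{\mathrm T}Sv}{|v|^2}\,v+\Big(\frac{v^{\mathrm T}Sv}{n}\Big)^{1/2}P_v^\perp g,\tag{6.2}$$
where $g\sim\mathcal N(0,I_p)$ is independent of $(v,X^{\mathrm T}v)$. The same formula holds with $z$ in place of $v$.

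**Lemma 6.1.** *We have $D_s(Y)\le sp$ and $D_s(Y)\le\mathbb E D_s(Y\mid\mathcal G)$ for every $\sigma$-field $\mathcal G$. If the $Y_j$ are independent, then $D_{\sum s_j}(\sum Y_j)\le\sum D_{s_j}(Y_j)$.*

**Proof.** For the first bound, take $\rho=\operatorname{law}(Y)$. For the second, mix the conditional couplings. For the third, take independent couplings $Y_j=H_j+\sqrt{s_j}\,\Xi_j+\zeta_j$, with $\Xi_j$ standard Gaussian and independent of $H_j$. Moving $\mathbb E\zeta_j$ into $H_j$ does not increase the cost. Then $\mathbb E|\sum\zeta_j|^2=\sum\mathbb E|\zeta_j|^2$. □

**Lemma 6.2.** *Let $0<\Delta<\gamma_1$ and $\xi\sim G$. Suppose that $Z\sim\mathcal N(\gamma_1\xi,\gamma_1)$ given $\xi$, and that $\hat\xi$ is conditionally independent of $\xi$ given $Z$. Suppose also that $Z=H+\sqrt\Delta\,\Xi$, where $\Xi\sim\mathcal N(0,1)$ is independent of $(H,\xi,\hat\xi)$. Then*
$$\mathbb E(\xi-\hat\xi)^2\ge\operatorname{mmse}(\gamma_1-\Delta).$$

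**Proof.** Put $\gamma=\gamma_1-\Delta$ and $Z'=H-\Delta\xi$. Characteristic functions show that $Z'\sim\mathcal N(\gamma\xi,\gamma)$ given $\xi$. The law of $Z'$ given $(Z,\xi)$ is then $\mathcal N(\gamma Z/\gamma_1,\gamma\Delta/\gamma_1)$, which does not involve $\xi$.

Fix a Borel set $F$, and let $k_\xi(Z')=\mathbb P(\hat\xi\in F\mid Z',\xi)$. By the two independence assumptions,
$$\mathbb E[k_\xi(Z')\mid Z,\xi]=\mathbb P(\hat\xi\in F\mid Z,\xi)=\mathbb P(\hat\xi\in F\mid Z).$$
So a fixed Gaussian convolution of $k_\xi$ does not depend on $\xi$. Gaussian convolution is injective on bounded functions, hence $k_\xi$ does not depend on $\xi$, up to null sets. Thus $\hat\xi$ is conditionally independent of $\xi$ given $Z'$, and the bound follows. □

### 6.2. Proof of Proposition 3.1

Suppose that the proposition fails. Along a sequence $p\to\infty$ we then have $c\to0$ with $cp\to\infty$, and examples satisfying (3.3) for which the event $\mathcal E$ in (3.4) has probability larger than $e^{-cp}$.

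Call a law *admissible* if its density with respect to $\mathbb P$ is at most $e^{cp}$. An event of exponentially small $\mathbb P$-probability has vanishing probability under every admissible law. The law $\mathbb P'=\mathbb P(\cdot\mid\mathcal E)$ is admissible. With $\hat x=\sqrt{p/\theta}\,\hat z$, we thus have, under $\mathbb P'$,
$$p^{-1}|x-\hat x|^2\le r_2/\theta+o_P(1).\tag{6.3}$$
We shall contradict this by examining one coordinate.

*Step 1. Resampling a few coordinates.* Reveal $\Pi$, and then the coordinates of $x$ in an independent uniformly random order. Let $J$ be the set of the last $l$ indices and $i$ the first of these. The chain rule gives
$$\sum_{l=1}^p\mathbb E'\,\mathrm{KL}\big(\mathbb P'(x_i\in\cdot\mid J,i,x_{J^c},\Pi)\ \big\|\ \mathbb P(x_i\in\cdot\mid J,i,x_{J^c},\Pi)\big)\le cp .$$
Put $k=\lceil\sqrt c\,p\rceil$, and fix $l\in[k,2k]$ whose term is at most $\sqrt c$. Then $cp\ll l\ll p$. Define an admissible law $\mathbb Q$ by
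$$\frac{d\mathbb Q}{d\mathbb P}=\frac{\mathbb P(\mathcal E\mid J,x_{J^c},\Pi)}{\mathbb P(\mathcal E)}.\tag{6.4}$$
Under $\mathbb Q$, the variable $(J,i,x_{J^c},\Pi)$ has its $\mathbb P'$-law, and the rest is drawn conditionally according to $\mathbb P$. By Pinsker's inequality, the laws of $(x_i,\hat x_i)$ under $\mathbb P'$ and $\mathbb Q$ differ by $o(1)$ in total variation. Hence, by (6.3),
$$\limsup\mathbb E_{\mathbb Q}\min\{(x_i-\hat x_i)^2,L\}\le r_2/\theta\qquad\text{for every }L.\tag{6.5}$$

Couple $\mathbb P'$ and $\mathbb Q$ so that $(J,x_{J^c},\Pi)$ agree. Under an admissible law, Jensen's inequality gives
$$\lambda_0\,\mathbb E|x_J|^2\le cp+l\log\int e^{\lambda_0t^2}dG=o(p).$$
So the two copies of $z$ are at distance $o_P(1)$. The $\mathbb P'$-copy is at distance more than $\varrho$ from $\mathcal B_\Pi$, hence $\mathbb Q(z\in\mathcal B_\Pi)\to0$. With (3.3), this yields
$$\mathbb Q\big(\mathcal D(\Pi,z)\le c\big)\to1.\tag{6.6}$$
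In the rest of the proof we work under $\mathbb Q$.

*Step 2. A scalar observation.* Under $\mathbb P$, the pairs $(x_j,g_j)$ from (6.2) are i.i.d. Relative entropy with respect to a product measure is superadditive. Since $i$ is uniform in $J$, the $\mathbb Q$-law of $(x_i,g_i)$ has relative entropy at most $cp/l\to0$ with respect to $G\otimes\mathcal N(0,1)$. Admissibility also gives, in probability,
$$|v|\to1,\qquad v^{\mathrm T}Sv\to\alpha,\qquad S_{ii}\to1,\qquad p^{-1/2}\langle g,v\rangle\to0 .$$
By (6.2), $\sqrt p\,(Sv)_i=\alpha x_i+\sqrt{\alpha y}\,g_i+o_P(1)$.

Let $v'$ be $v$ with its $i$th coordinate replaced by zero. Put $\gamma_1=\gamma(1)=\theta^2\alpha/y$ and
$$Z=\frac\theta y\sqrt p\,(Sv')_i=\frac\theta y\big(\sqrt p\,(Sv)_i-S_{ii}x_i\big)=\gamma_1x_i+\sqrt{\gamma_1}\,g_i+o_P(1).\tag{6.7}$$
Up to a term free of $v$, the log-likelihood of the sample is
$$-\frac n2\log(1+\beta|v|^2)+\frac n2\,\frac{\beta\,v^{\mathrm T}Sv}{1+\beta|v|^2}.$$
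When the $i$th coordinate of $x$ moves from $0$ to $t$, it increases by
$$tZ+\frac{t^2}{2y}\big(\theta S_{ii}-\theta-\theta^2v'^{\mathrm T}Sv'\big)+o_P(1)=tZ-\frac{\gamma_1t^2}2+o_P(1),$$
locally uniformly in $t$.

The density (6.4) is a function of $(J,i,X,(x_j)_{j\ne i})$. So the conditional law of $x_i$ given these variables is the same as under $\mathbb P$, and is given by Bayes' formula. Since $x_i$ and $Z$ are tight, this law is at total variation distance $o_P(1)$ from the law proportional to
$$\exp(tZ-\gamma_1t^2/2)\,G(dt).\tag{6.8}$$
Both $Z$ and $\hat x_i$ are functions of the conditioning variables.

*Step 3. The residual noise.* Given $(J,i,x,\Pi)$, the matrix $X$ has the law $\mathbb P(\cdot\mid\Pi,z)$. On the event in (6.6), choose a coupling, depending only on $(\Pi,z)$, such that
$$\sqrt p\,Sz=H+\sqrt{sp/n}\;\Xi+\zeta,\qquad\mathbb E[|\zeta|^2\mid\Pi,z]\le2cp .$$
Here $\Xi\sim\mathcal N(0,I_p)$ is independent of $(H,J,i,x,\Pi)$. Off that event, use any coupling with this independence.

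On the event in (6.6), at most $2\sqrt c\,p$ indices $j$ satisfy $\mathbb E[\zeta_j^2\mid\Pi,z]>\sqrt c$. Under $\mathbb P$, the set $J$ is independent of $(\Pi,z)$. It contains $\varepsilon l$ or more of these indices with probability at most $2^l(2\sqrt c)^{\varepsilon l}$, which is $o(e^{-cp})$ for each $\varepsilon>0$. Therefore $\zeta_i\to0$ in $\mathbb Q$-probability. As $z=(\sqrt\theta+o_P(1))v$, formula (6.7) becomes
$$Z=H'+\sqrt\Delta\,\Xi_i+o_P(1),\qquad H'=\frac{\sqrt\theta H_i-\theta x_i}{y},\qquad\Delta=\frac{\theta s}y .$$

*Step 4. Passage to the limit.* The vector $(x_i,\hat x_i,Z,H',\Xi_i)$ is tight. Take a weak limit $(\xi,\hat\xi,Z,H,\Xi)$. The independence of $\Xi$ passes to the limit. The kernel (6.8) is weakly continuous in $Z$, so it is the law of $\xi$ given $(Z,\hat\xi)$. With (6.7), all the hypotheses of Lemma 6.2 hold. By (6.5) and (3.2),
$$r_2/\theta\ge\mathbb E(\xi-\hat\xi)^2\ge\operatorname{mmse}(\gamma(q_0)),$$
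which contradicts (3.1). □

### 6.3. Proof of Proposition 3.2

Put $\kappa=c/2$ and $r_4=(1+r_3)/2$. Choose $K\ge1$ and $\varepsilon>0$ with $y(\varepsilon+sC_0/K)<c$. Let $b$ be given by Theorem 7.1 for these constants, with $r_-=r_1$ and $r_+=r_4$. Take $m>3/(by)$. The block sizes $N_j$ are then at most $bp$ for large $p$.

Suppose that $\nu$ is a probability measure on $\mathcal B(A)$ under which every ball of radius $\sqrt{r_1}$ has mass at most $e^{-cp/2}$. Choose $z_0$ to maximize
$$\int\exp(-\kappa p|z-z_0|^2/2)\,\nu(dz),$$
and let $\tilde\nu$ be the probability measure proportional to this integrand times $\nu$. Comparing $z_0$ with $z_0+h/(\kappa p)$ gives
$$\int e^{\langle h,z-z_0\rangle}d\tilde\nu\le e^{|h|^2/(2\kappa p)},\qquad h\in\mathbb R^p.\tag{6.9}$$
Comparing $z_0$ with $0$ shows that the maximum is at least $e^{-\kappa pr_3/2}$. Consequently
$$\tilde\nu\{|z-z_0|^2\le r_1\}\le e^{-cp/4},\qquad\tilde\nu\{|z-z_0|^2>r_4\}\le e^{-\kappa p(r_4-r_3)/2}.$$

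Let $X_{(j)}$ be the $j$th block. Call it *light* for $z$ if
$$\mathbb E\big[|X_{(j)}^{\mathrm T}z|^2\mid X\in A,z\big]\le KN_j .$$
By (3.5), the other blocks contain at most $C_0n/K$ columns in all.

Classify the points with $r_1<|z-z_0|^2\le r_4$ by their set of light blocks, and by the value of $|z-z_0|^2$ to within $1/p$. Some class has $\tilde\nu$-mass at least $2^{-m-1}/p$. Let $\nu'$ be $\tilde\nu$ conditioned on that class. By (6.9), $\nu'$ is $(\kappa,r,K)$-flat in the sense of (7.1), for some $r\in[r_1,r_4]$ and for each $N=N_j$.

Given $z$ and $X\in A$, the blocks are independent, and each is conditioned on an event of probability at least $e^{-\delta p^2}$. Moreover $nSz=\sum_jX_{(j)}X_{(j)}^{\mathrm T}z$. Apply Theorem 7.1 to the light blocks and the bound $D_{sN_j}\le sN_jp$ to the others. Lemma 6.1 gives
$$\int\mathcal D(A,z)\,\nu'(dz)\le\frac pn\Big(\varepsilon+\frac{sC_0}K\Big)<c .$$
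This is impossible, because $\nu'$ is carried by $\mathcal B(A)$. □

### 6.4. Proof of Theorem 3.1

Choose $q_0<\min(q,1)$ with $\Phi(q_0)<q_0$, and use the notation of Section 3.1. It suffices to treat protocols, and we may fix the seed. We shall find $m$ and an exponential rate that serve for every sequence $B=o(p^2)$. The existence of a fixed $\delta$ then follows by a diagonal argument.

Let $\Pi_t$ be the first $t$ bits of the transcript, and put $\delta_p=(B+p)/p^2$. We first check that the pair $(\Pi_t,z)$ satisfies (3.5) except on an event of probability at most $e^{-c_0p}$, where $c_0$ depends only on $(G,\beta,y)$.

* The first condition follows from $r_3>\theta$.
* Given $z$, the variable $nz^{\mathrm T}Sz$ is $|z|^2/(1-|z|^2)$ times a $\chi_n^2$ variable. Thus $\mathbb E[\exp(nz^{\mathrm T}Sz/C_0)\mid z]\le2^{n/2}$ when $|z|^2\le r_3$. By the inequalities of Jensen and Markov, the second condition then fails with probability at most $2^{n/2}e^{-n}$.
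* The third condition fails with probability at most $2^Be^{-B-p}$.

Put $\varrho=(\sqrt{r_2}-\sqrt{r_1})/2$. Take $c$ from Proposition 3.1, and then $m$ from Proposition 3.2. By merging sites, we may assume that their sizes lie in $[n/m,3n/m]$. The sets $\mathcal B_\pi=\mathcal B(\pi)$ satisfy (3.3) at every time $t$. Let
$$\Omega_t=\{\operatorname{dist}(z,\mathcal B(\Pi_t))>\varrho\}.$$

At time zero there is no conditioning. Since $s<r_1/(1-r_1)$, formula (6.2) shows that $\mathcal D(\Pi_0,z)\to0$ uniformly for $r_1\le|z|^2\le r_3$. So $\mathcal B(\Pi_0)\subset\{|z|^2<r_1\}$ and $\Omega_0\supset\{|z|^2>r_2\}$. As $r_2<\theta$, the probability of $\Omega_0^c$ is exponentially small.

For a transcript $\pi$ of length $t+1$, define
$$\nu_\pi=\mathbb P\big(z\in\cdot\,,\ \Omega_t\setminus\Omega_{t+1},\ \Pi_{t+1}=\pi\big).$$
This measure can be carried into $\mathcal B(\pi)$ by moving each point by at most $2\varrho$. By Proposition 3.2, its total mass is at most
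$$e^{cp/2}\sup_{z_0}\nu_\pi\{|z-z_0|^2\le r_2\}.$$
Sum over the transcripts $\pi$ with a given last bit. A choice of one center for each of them is a function of $\Pi_t$, so Proposition 3.1 applies at time $t$. Adding the two values of the last bit, we get
$$\mathbb P(\Omega_t\setminus\Omega_{t+1})\le2e^{cp/2}e^{-cp}=2e^{-cp/2}.$$
Summing over $t$ and using Proposition 3.1 once more, we obtain for every function $\hat z$ of the transcript
$$\mathbb P(|z-\hat z|^2\le r_2)\le\mathbb P(\Omega_0^c)+2Be^{-cp/2}+e^{-cp}.$$

Finally, if $R(\hat v)>q_0$, then one of the two vectors $\hat z=\pm\sqrt{\theta q_0}\,\hat v$ satisfies
$$|z-\hat z|^2\le|z|^2-2q_0\sqrt\theta\,|z|+\theta q_0 .$$
At $|z|^2=\theta$ the right side equals $r_0<r_2$. It therefore exceeds $r_2$ with exponentially small probability. This proves the theorem. □

### 6.5. Proofs of the corollaries

If $G$ is centered, then $\operatorname{mmse}(\gamma)=1-\gamma+o(\gamma)$ as $\gamma\to0$ [17]. Hence $\Phi'(0)=\beta^2/y$, and $q_*=0$ when $\beta^2<y$.

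When $\beta^2>y$, the largest eigenvalue of $S$ is separated from the others [4]. So $O(\log p)$ power iterations from a random start, carried out with $O(\log p)$ bits per coordinate, approximate its eigenvector. Each iteration takes one pass. With (2.1), this proves Corollary 3.1.

For Corollary 3.2, it remains to show attainment when $\beta^2>y$. Linear estimation gives $\operatorname{mmse}(\gamma)\le1/(1+\gamma)$, so $\Phi(q)>q$ on $(0,q_{\rm PCA})$. The iterates $\Phi^t(q_{\rm PCA})$ therefore increase to the smallest positive fixed point $q_1(y)$ of $\Phi$, and $q_1(y)\le q_*(y)$. A bounded number of AMP iterations needs $O(p\log p)$ bits and $O(1)$ further passes.

For $q>0$, the value $\Phi(q)$ is strictly decreasing in $y$. Hence $q_*(y')\le q_1(y)$ whenever $y'>y$. The intervals $(q_1(y),q_*(y))$ are thus disjoint, and only countably many of them are nonempty. □

## 7. Gaussian fluctuations of conditioned quadratic forms

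This section uses only the definition of $D_s$, Lemma 6.1 and the Gaussian inequalities recalled in Section 6.1.

Here $X$ is a $p\times N$ matrix and $\Gamma$ is its standard Gaussian law. For $|z|<1$, let $\Gamma_z$ be the law under which the columns are i.i.d. $\mathcal N(0,(I-zz^{\mathrm T})^{-1})$. Writing $u=X^{\mathrm T}z$, we have
$$\frac{d\Gamma_z}{d\Gamma}=(1-|z|^2)^{N/2}e^{|u|^2/2}.$$
A probability measure $\nu$ on the open unit ball is *$(\kappa,r,K)$-flat* if there is $z_0$ such that $f=z-z_0$ satisfies
$$r-\frac1p\le|f|^2\le r\quad\nu\text{-a.s.},\qquad\int e^{\langle h,f\rangle}d\nu\le\exp\Big(\frac{|h|^2}{2\kappa p}+KN\Big)\quad(h\in\mathbb R^p).\tag{7.1}$$
Throughout the section, $\kappa>0$, $K\ge1$ and $0<r_-<r_+<1$ are fixed, and $r\in[r_-,r_+]$. We let $p\to\infty$ with $N/p$ bounded away from zero. The constant $b$ below does not depend on this lower bound.

**Theorem 7.1.** *Let $0<s<r_-/(1-r_-)$ and $\varepsilon>0$. There is $b>0$ with the following property. Suppose that $N\le bp$ and $0<\delta_p\to0$. Let $\nu$ be $(\kappa,r,K)$-flat, and let $A$ be a measurable set such that, for $\nu$-almost every $z$,*
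$$\Gamma_z(A)\ge e^{-\delta_pp^2},\qquad\mathbb E_{\Gamma_z}\big[|X^{\mathrm T}z|^2\mid A\big]\le KN .$$
*Then, for large $p$, with $X$ distributed according to $\Gamma_z(\cdot\mid A)$,*
$$\int D_{sN}(XX^{\mathrm T}z)\,\nu(dz)\le\varepsilon Np .$$

We first show that $X^{\mathrm T}z$ cannot be predicted from $X$ with squared error below $Nr/(1-r)$. We then show that $X$ acts on the unpredictable part as a fresh Gaussian matrix would.

### 7.1. Two lemmas on the vector $X^{\mathrm T}z$

**Lemma 7.1.** *Let $t,\varepsilon\in(0,1)$. There are $b,\eta,C>0$ such that the following holds for $N\le bp$, for large $p$ and for every $(\kappa,r,K)$-flat measure $\mu$. With probability at least $1/2$, a matrix $Y$ of law $\Gamma$ satisfies*
$$\int e^{t|Y^{\mathrm T}f|^2/2}d\mu\le e^{\varepsilon N}(1-tr)^{-N/2}\tag{7.2}$$
*and, simultaneously for all subspaces $U\subset\mathbb R^N$ of dimension at most $\eta N$,*
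$$\int_{|Y^{\mathrm T}f|^2\le CN}e^{|P_U^\perp Y^{\mathrm T}f|^2/2}d\mu\ge e^{-\varepsilon N}(1-r)^{-N/2}.\tag{7.3}$$

**Proof.** By Markov's inequality, (7.2) holds with probability tending to one.

Put $L_0=2/(1-r_+)$. For $w\in\mathbb R^N$ with $|w|^2\le L_0N$, let
$$\mathcal Z(w)=\int\exp\big(\langle f,Yw\rangle-|f|^2|w|^2/2\big)\,d\mu .$$
Then $\mathbb E\mathcal Z(w)=1$. Jensen's inequality with exponent $\tau=\sqrt{p/N}\ge1$ and (7.1) give
$$\mathbb E\mathcal Z(w)^2=\iint e^{|w|^2\langle f,f'\rangle}d\mu\,d\mu\le\exp\Big(\frac{\tau L_0^2N^2}{2\kappa p}+\frac{KN}\tau\Big)\le e^{C'\sqrt b\,N}.$$
By the Paley–Zygmund inequality, $\mathcal Z(w)\ge1/2$ with probability at least $e^{-C'\sqrt bN}/4$. The function $\log\mathcal Z(w)$ is $\sqrt{L_0N}$-Lipschitz in $Y$. Concentration first shows that its mean is at least $-C''b^{1/4}N-o(N)$. For small $b$, it then shows that $\mathcal Z(w)\ge e^{-\varepsilon N/2}$ with probability $1-o(1)$, uniformly in $w$.

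Let $C=(\sqrt{L_0}+3)^2$, and let $\bar{\mathcal Z}(w)$ be the same integral restricted to $|Y^{\mathrm T}f|^2\le CN$. Under the exponential tilt, $Y^{\mathrm T}f$ has the law $\mathcal N(|f|^2w,|f|^2I)$. Hence $\mathbb E[\mathcal Z(w)-\bar{\mathcal Z}(w)]\le e^{-2N}$. It follows that $\bar{\mathcal Z}(w)\ge e^{-\varepsilon N/2}/2$ with probability $1-o(1)$.

Now give $w$ the law $\mathcal N(0,(1-r)^{-1}I_N)$. By Fubini's theorem, with probability $1-o(1)$ over $Y$, the set
$$\{w:|w|^2\le L_0N,\ \bar{\mathcal Z}(w)\ge e^{-\varepsilon N/2}/2\}$$
has measure at least $3/4$. Fix such a $Y$ and any $U$ of dimension at most $\eta N$. The set $\{|P_Uw|^2\le2L_0\eta N\}$ also has measure at least $3/4$. On the intersection, $\langle Y^{\mathrm T}f,w\rangle$ differs from $\langle P_U^\perp Y^{\mathrm T}f,w\rangle$ by $O(\sqrt\eta N)$ whenever $|Y^{\mathrm T}f|^2\le CN$. Also $|f|^2|w|^2=r|w|^2+O(1)$ there.

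Integrate $\bar{\mathcal Z}(w)$ over the intersection and use the identity
$$\mathbb E_w\exp\big(\langle a,w\rangle-r|w|^2/2\big)=(1-r)^{N/2}e^{|a|^2/2}.$$
This gives (7.3) when $\eta$ is small. □

For a measure $\mu$, let $\mu_X$ be the probability measure proportional to $e^{|u|^2/2}\mu(dz)$.

**Lemma 7.2.** *Let $0<s<r_-/(1-r_-)$ and $L\ge1$. There are $b,c_1>0$ such that the following holds for $N\le bp$, for large $p$ and for every $(\kappa,r,K)$-flat measure $\mu$. For all $X$ outside a set of $\Gamma$-measure at most $e^{-c_1N^2}$,*
$$\sup_{a\in\mathbb R^N}\mu_X\big\{|u|^2\le LN,\ |u-a|^2\le sN\big\}\le e^{-c_1N}.$$

**Proof.** Choose $\lambda,\varepsilon\in(0,1)$ such that
$$\log\Big(1+\frac{\lambda r_-}{1-r_-}\Big)>\lambda s+12\varepsilon,$$
and put $t=1-\lambda$. Define
$$I_0=\int e^{|u|^2/2}d\mu\ge1,\qquad I(a)=\int_{|u|^2\le LN}e^{|u|^2/2-\lambda|u-a|^2/2}d\mu .$$
The probability in the lemma is at most $e^{\lambda sN/2}I(a)/I_0$. Since $(1-tr)/(1-r)=1+\lambda r/(1-r)$, it suffices to prove
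$$\sup_aI(a)\le e^{6\varepsilon N}\Big(\frac{1-r}{1-tr}\Big)^{N/2}I_0 .\tag{7.5}$$

*The exceptional set.* Consider the slabs
$$\mathcal V=\{z:|\langle h,z\rangle-k|\le\varepsilon N\},\qquad h\in p^{-1}\mathbb Z^p,\quad k\in\mathbb Z,\quad|h|,|k|\le p^2 .$$
There are $e^{O(p\log p)}$ of them. Retain those with $\mu(\mathcal V)\ge e^{-K'N}$, where $K'=L+1/(1-r_+)$. For a retained slab, $\mu(\cdot\mid\mathcal V)$ is $(\kappa,r,K+K')$-flat. Lemma 7.1 gives a set $\mathcal Y_{\mathcal V}$ of measure at least $1/2$ on which (7.2) and (7.3) hold for this conditional measure. We are free to decrease $\eta$.

By concentration and a union bound, all $X$ outside a set of measure at most $e^{-\eta^2N^2/4}$ have two properties. First, $\|X\|_F\le2p$. Second, for every retained slab there is $Y\in\mathcal Y_{\mathcal V}$ with $\|X-Y\|_F\le\eta N$. Fix such an $X$.

*Choice of a slab.* We may assume that $\sup I\ge e^{-N/(2(1-r_+))}$, since otherwise (7.5) holds. Let $a$ maximize $I$, and let $\tilde\mu$ be the probability measure obtained by normalizing the integrand of $I(a)$. The inequality $I(a+h)\le I(a)$ reads
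$$\int e^{\lambda\langle h,u-a\rangle}d\tilde\mu\le e^{\lambda|h|^2/2}.$$
So under $\tilde\mu$ the vector $u$ has mean $a$ and covariance matrix at most $\lambda^{-1}I_N$. In particular $|a|^2\le LN$.

We have $\langle a,u-a\rangle=\langle Xa,z\rangle-|a|^2$. Let $\mathcal V$ be the slab obtained by rounding $Xa$ to $h$ and $|a|^2$ to $k$. Then
$$|\langle a,u-a\rangle|\le\varepsilon N+2\quad\text{on }\mathcal V,\tag{7.6}$$
and $\tilde\mu(\mathcal V)\ge3/4$ by Chebyshev's inequality. As $d\tilde\mu/d\mu\le e^{K'N/2}$, this slab is retained. Take the corresponding $Y$.

Let $U$ be spanned by $a$, by $X^{\mathrm T}z_0$, and by the first $\lfloor\eta N/2\rfloor$ right singular vectors of $X-Y$. Then $\dim U\le\eta N$. The remaining singular values of $X-Y$ are at most $\sqrt{2\eta N}$, so
$$|P_U^\perp(u-a)-P_U^\perp Y^{\mathrm T}f|\le\sqrt{2\eta N}\qquad\mu\text{-a.s.}\tag{7.7}$$

*Lower bound for $I_0$.* Write $|u|^2=|a|^2+2\langle a,u-a\rangle+|u-a|^2$. On $\mathcal V\cap\{|Y^{\mathrm T}f|^2\le CN\}$, inequalities (7.6) and (7.7) give
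$$|u|^2\ge|a|^2+|P_U^\perp Y^{\mathrm T}f|^2-2\varepsilon N-O(\sqrt\eta N).$$
For small $\eta$, (7.3) yields
$$I_0\ge\mu(\mathcal V)\,e^{|a|^2/2-3\varepsilon N}(1-r)^{-N/2}.$$

*Upper bound for $I(a)$.* By the covariance bound and Markov's inequality, the set $\mathcal V\cap\{|P_U(u-a)|^2\le4\eta N/\lambda\}$ has $\tilde\mu$-mass at least $1/2$. Also $|u-a|\le2\sqrt{LN}$, $\tilde\mu$-almost surely. On this set, (7.6) and (7.7) therefore give
$$|u|^2-\lambda|u-a|^2\le|a|^2+t|Y^{\mathrm T}f|^2+2\varepsilon N+O(\sqrt\eta N).$$
For small $\eta$, (7.2) yields
$$I(a)\le\mu(\mathcal V)\,e^{|a|^2/2+3\varepsilon N}(1-tr)^{-N/2}.$$
The ratio of the two bounds is (7.5). □

### 7.2. Proof of Theorem 7.1

Draw $z$ from $\nu$, and then $X$ from $\Gamma_z(\cdot\mid A)$. Put
$$\Lambda(z)=\mathbb E_\Gamma[e^{|u|^2/2}\mid A]\ge1 .$$
The density of $\Gamma_z(\cdot\mid A)$ with respect to $\Gamma(\cdot\mid A)$ is $e^{|u|^2/2}/\Lambda(z)$. Hence
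$$\mathrm{KL}\big(\Gamma_z(\cdot\mid A)\,\|\,\Gamma(\cdot\mid A)\big)+\log\Lambda(z)=\tfrac12\mathbb E[|u|^2\mid z]\le KN/2 .$$
Both terms on the left are nonnegative, so each is at most $KN/2$. The bound on the first term controls the mutual information $\mathsf I(z;X)$. Together with the hypothesis on $\Gamma_z(A)$, we obtain
$$\mathsf I(z;X)\le KN/2,\qquad\mathrm{KL}(\operatorname{law}(X)\,\|\,\Gamma)\le\delta_pp^2+KN/2 .\tag{7.8}$$
The bound on the second term shows that the probability measure $\mu$ proportional to $\nu/\Lambda$ is $(\kappa,r,2K)$-flat. The conditional law of $z$ given $X$ is exactly $\mu_X$.

Choose $L\ge1$ with $sK/L\le\varepsilon/3$, and choose $s'$ with $s<s'<r_-/(1-r_-)$. Take $b$ so small that $4KLb\le\varepsilon/3$ and that Lemma 7.2 applies to $\mu$ with $s'$ and $L$. The second entropy in (7.8) is $o(N^2)$. So $X$ lies in the exceptional set of that lemma with probability $o(1)$.

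Put $k=\lceil\sqrt{\delta_p}\,p\rceil=o(p)$. Given $X$, draw $z^1,\dots,z^k$ independently from $\mu_X$. Each pair $(z^l,X)$ has the law of $(z,X)$. Let
$$u^l=X^{\mathrm T}z^l,\qquad U_l=\operatorname{span}(u^1,\dots,u^l),\qquad E_l=\operatorname{span}(z^1,\dots,z^l),\qquad\sigma_l=|P_{U_{l-1}}^\perp u^l| .$$
The ball of radius $\sqrt{LN}$ in $U_{l-1}$ has a $\sqrt{(s'-s)N}$-net with $e^{O(k)}$ points. Apply Lemma 7.2 at each of them, conditionally on $(X,z^1,\dots,z^{l-1})$. With Markov's inequality for $|u^l|^2$, we get, uniformly in $l\le k$,
$$\mathbb P\big(\sigma_l^2\notin[sN,LN]\big)\le K/L+o(1).\tag{7.9}$$

Let $\mathcal G_l$ be generated by $z^1,\dots,z^l$, by $u^1,\dots,u^l$, and by $Xu^1,\dots,Xu^{l-1}$. Consider first the reference law $\Gamma\otimes\nu^{\otimes k}$ for $(X,z^1,\dots,z^k)$. Under it, the generators involving $X$ are successive linear measurements of a Gaussian matrix, each chosen in terms of the previous ones. Given $\mathcal G_l$, the part $P_{E_l}^\perp XP_{U_{l-1}}^\perp$ therefore keeps its original Gaussian law. Hence the reference law of $Xu^l$ given $\mathcal G_l$ is
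$$\mathcal N(H_l,\sigma_l^2P_{E_l}^\perp),\tag{7.10}$$
for some $\mathcal G_l$-measurable vector $H_l$.

Let $\mathcal K_l$ be the relative entropy of the true conditional law of $Xu^l$ given $\mathcal G_l$ with respect to (7.10). By the chain rule and (7.8),
$$\sum_{l=1}^k\mathbb E\mathcal K_l\le\mathrm{KL}(\operatorname{law}(X)\,\|\,\Gamma)+k\,\mathsf I(z;X)\le\delta_pp^2+kKN .$$
Fix $l$ with $\mathbb E\mathcal K_l\le KN+o(p)$.

The law (7.10) is at squared $W_2$-distance at most $k\sigma_l^2$ from $\mathcal N(H_l,\sigma_l^2I)$. When $\sigma_l^2\in[sN,LN]$, the latter law has $\mathcal N(0,sNI)$ as a convolution factor, and (6.1) gives
$$D_{sN}(Xu^l\mid\mathcal G_l)\le LN(4\mathcal K_l+2k).$$
Otherwise we use the bound $sNp$. Since $z^l$ is $\mathcal G_l$-measurable, Lemma 6.1 and (7.9) yield
$$\mathbb E D_{sN}(Xu^l\mid z^l)\le\mathbb E D_{sN}(Xu^l\mid\mathcal G_l)\le Np\Big(4KLb+\frac{sK}L+o(1)\Big)\le\varepsilon Np .$$
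The left side is the integral in the theorem. □
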